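# Virtual fibrations of number rings and Mazur's conjecture

Claude

*Autonomous unpublished manuscript*

## § 0. Introduction

The aim of this paper is to prove for number rings, after a finite base change, a finiteness property on which the Weil-étale formalism for function fields rests. Over a finite field, Weil-étale cohomology [Li1] is the cohomology of Frobenius acting on that of the geometric fibre. The $\ell$-adic cohomology of this fibre is of finite type, so Frobenius has a characteristic polynomial, whose leading term is studied by cup product with a class in $H^1$. In [Li2] Lichtenbaum attached to a number ring a real-valued class $\psi$ with the same role, and asked for finiteness theorems and special value formulas for all arithmetic schemes. With $p$-adic coefficients, such a class on a number field $L$ is a homomorphism $\psi:G_L\to\mathbb Z_p$. Its fibre is a $\mathbb Z_p$-extension $L_\infty/L$, and the first question is whether $\psi$ can be chosen so that cohomology over $L_\infty$ is as small as geometry suggests.

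The test case is the cohomology of $\mathbb G_m$ on an arithmetic surface, whose essential part is the Selmer group of a Jacobian. So let $A$ be an abelian variety of dimension $g$ over $L$. For $\mathfrak p\mid p$ let $h_{\mathfrak p}$ be the height of its formal group over a field where it is semistable. Call $A$ *potentially ordinary* if every $h_{\mathfrak p}$ equals $g$. Let $\mathfrak X(A)$ be the Pontryagin dual of the $p^\infty$-Selmer group of $A$ over $L_\infty$, a module over the Iwasawa algebra $\Lambda$. One would like to have:

a) The $\Lambda$-rank of $\mathfrak X(A)$ is $\sum_{\mathfrak p\mid p}[L_{\mathfrak p}:\mathbb Q_p](h_{\mathfrak p}-g)$. In particular $\mathfrak X(A)$ is torsion if $A$ is potentially ordinary.

b) For some $A'$ isogenous to $A$, the $\mu$-invariant of $\mathfrak X(A')$ is zero.

c) If $A$ is potentially ordinary, then $A(L_\infty)$ is finitely generated modulo torsion.

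For the cyclotomic $\mathbb Z_p$-extension, a) and c) are conjectures of Mazur [M], extended to the non-ordinary case by Schneider [S1]. Greenberg [G3] conjectured b) for ordinary elliptic curves over $\mathbb Q$. Mazur's conjecture is known when the Selmer group over $L$ is finite. By Kato [K] and Rohrlich [R] it is also known for elliptic curves defined over $\mathbb Q$ when $L/\mathbb Q$ is abelian. In general it is open.

We prove that **for every abelian variety over a number field $K$ and every prime $p$, there is a finite extension $L/K$ such that a), b) and c) hold for a dense open set of $\mathbb Z_p$-extensions of $L$** (Theorem 7.2 and Corollary 7.3). Nothing is assumed about modularity, the Galois module $A[p]$, or Tate–Shafarevich groups. This is a case of a theorem on the Selmer groups of [G2]. For any Galois module in characteristic $p$ and any local conditions of Greenberg's type, the only obstruction which survives a suitable base change is the Euler characteristic of a submodule (Theorem 5.2).

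Twisting by a character ramified at well-chosen primes is a familiar way to shrink a Selmer group; we take this idea from Mazur and Rubin [MR1], [MR2]. The difficulty is that such a character lies in no $\mathbb Z_p$-extension. We therefore fit two such characters into an extension with group $\mathbb Z_p[\zeta_p]\rtimes\mathbb Z/p$. In characteristic $p$ this group has an induced representation which is a deformation of the trivial one. We then use auxiliary primes of two kinds, distinguished by how far they split in the cyclotomic tower. One kind moves the Selmer group. The other is invisible to it, and removes the obstruction to building the extension. The model for the statement is Agol's virtual fibering criterion [A]. The control of class groups by auxiliary primes is in the spirit of Ozaki [O], and cup products were used to bound Iwasawa modules by McCallum and Sharifi [McS].

Two remarks on the scope of the result:

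1) It falls short of the conjectures of [Li2], and of Mazur's conjecture itself. We obtain nothing about the cyclotomic extension or about values of complex $L$-functions, and $L$ is not explicit.

2) The cyclotomic extension cannot always serve, since Drinen [D] has shown that b) can fail for it over number fields other than $\mathbb Q$.

## § 1. Selmer groups along a $\mathbb Z_p$-extension

Let $K$ be a number field, and let $k$ be a finite extension of $\mathbb F_p$ or of $\mathbb Q_p$.

**Definition 1.1.** A *filtered module* is a finite-dimensional, finitely ramified, continuous representation $M$ of $G_K$ over $k$, with a subspace $M_w^+$ for each prime $w\mid p$ of $\bar K$, such that $M^+_{gw}=gM_w^+$ for $g\in G_K$. For a prime $\mathfrak p\mid p$ of $K$ we write $M^+_{\mathfrak p}$ for $M_w^+$ at a chosen $w\mid\mathfrak p$, and $M_{\mathfrak p}^-=M/M_{\mathfrak p}^+$. Submodules are filtered by intersection and quotients by image. We put
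$$\delta_K(M)=\sum_{\mathfrak p\mid p}[K_{\mathfrak p}:\mathbb Q_p]\Big(\dim M_{\mathfrak p}^+-\tfrac12\dim M\Big),\qquad \nu_K(M)=\max_{N}\delta_K(N),$$
where $N$ runs through the submodules of $M$, including $0$.

For totally imaginary $K$, $\delta_K$ is the quantity which governs the change of $\mu$ under isogeny [S2]. It is additive in short exact sequences, and $\delta_L=[L:K]\delta_K$. If $N\subset M\oplus M'$ has projection $N'\subset M'$, then $\delta_K(N)\le\delta_K(N\cap M)+\delta_K(N')$. Hence $\nu_K(M\oplus M')=\nu_K(M)+\nu_K(M')$.

Until § 6 the field $k$ is finite, and unmarked tensor products are over $\mathbb F_p$. We filter $M^*=\operatorname{Hom}(M,\mu_p)$ by the annihilators of the $M_w^+$, so that $\delta_K(M^*)=-\delta_K(M)$.

Fix a finite set $S$ of finite primes of $K$ containing those above $p$ and those where $M$ ramifies. For an extension $L$ of $K$, let $G_S(L)$ be the Galois group of its maximal extension unramified outside $S$ and infinity. Now let $L/K$ be finite, with $L$ totally imaginary. The $\mathbb Z_p$-extensions $L_\infty/L$ are given by the surjections $\psi\in\operatorname{Hom}(G_L,\mathbb Z_p)\simeq\mathbb Z_p^d$, and are topologized accordingly, as in [G1]. We call $\psi$ *admissible* if it is non-zero on the inertia group of every prime above $p$ and on the decomposition group of every prime above $S$. The cyclotomic $\psi$ is admissible, so the admissible $\psi$ form a dense open set.

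Let $R=\mathbb F_p[[t]]$ and $\Omega=\mathbb F_p((t))$. Let $\Omega_\psi$ be $\Omega$ with $g\in G_L$ acting by $(1+t)^{\psi(g)}$.

**Definition 1.2.** We put
$$\operatorname{Sel}(L_\infty,M)=\ker\Big(H^1(G_S(L_\infty),M)\to\prod_{w\mid p}H^1(L_{\infty,w},M_w^-)\Big),$$
$$\operatorname{Sel}(L,M\otimes\Omega_\psi)=\ker\Big(H^1(G_S(L),M\otimes\Omega_\psi)\to\prod_{\mathfrak p\mid p}H^1(L_{\mathfrak p},M_{\mathfrak p}^-\otimes\Omega_\psi)\Big).$$
We write $s_\psi(M)$ for the dimension of the second group over $k((t))$.

**Proposition 1.3.** *The corank of $\operatorname{Sel}(L_\infty,M)$ over $k[[\operatorname{Gal}(L_\infty/L)]]$ is $s_\psi(M)$.*

Proof. The module $\Omega_\psi/R$ is isomorphic to the module of continuous $\mathbb F_p$-valued functions on $\operatorname{Gal}(L_\infty/L)$. By Shapiro's lemma, $\operatorname{Sel}(L_\infty,M)$ is therefore given by the second formula of Definition 1.2, with $\Omega_\psi/R$ in place of $\Omega_\psi$. The cohomology groups with these coefficients are artinian $k[[t]]$-modules. The inverse limit along multiplication by $t$ is left exact, and takes them to the groups with coefficients in $\Omega_\psi$. It also takes a module of corank $r$ to a vector space of dimension $r$. ∎

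**Proposition 1.4.** *Let $\psi$ be admissible and let $N$ be a submodule of $M$. Then*

a) $s_\psi(N)\le s_\psi(M)\le s_\psi(N)+s_\psi(M/N)$;

b) $s_\psi(M)-s_\psi(M^*)=\delta_L(M)$;

c) $s_\psi(M)\ge[L:K]\,\nu_K(M)$.

Proof. For $v$ above $S$ and any finite module $N'$ in characteristic $p$, we have $H^0(L_v,N'\otimes\Omega_\psi)=0$. Indeed an open subgroup acts trivially on $N'$ and non-trivially on $\Omega_\psi$. So $H^1$ is left exact, locally and globally, and a) follows.

By local duality the local $H^2$ vanish too. We apply Tate's Euler characteristic formulas and the Poitou–Tate sequence ([NSW], Chapters VII and VIII) modulo $t^m$, and pass to the limit. The local $H^1$ vanish at $v\nmid p$, and
$$\dim H^1(L_{\mathfrak p},M_{\mathfrak p}^-\otimes\Omega_\psi)=[L_{\mathfrak p}:\mathbb Q_p]\dim M_{\mathfrak p}^-.$$
The global groups $H^i=H^i(G_S(L),M\otimes\Omega_\psi)$ satisfy $\dim H^1-\dim H^2=\frac12[L:\mathbb Q]\dim M$. There is an exact sequence
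$$0\to\operatorname{Sel}(L,M\otimes\Omega_\psi)\to H^1\to\prod_{\mathfrak p\mid p}H^1(L_{\mathfrak p},M_{\mathfrak p}^-\otimes\Omega_\psi)\to\operatorname{Sel}(L,M^*\otimes\Omega_{-\psi})^\vee\to H^2\to0.$$
The automorphism $1+t\mapsto(1+t)^{-1}$ of $\Omega$ shows that $s_{-\psi}=s_\psi$, and counting dimensions gives b). Part c) follows from a), and from b) applied to $N$. ∎

**Proposition 1.5.** *If $\psi_0$ is admissible, then $s_\psi(M)\le s_{\psi_0}(M)$ for all $\psi$ in a dense open set.*

Proof. Let $B=k[[x_1,\dots,x_d]]$ be the completed group algebra of the Galois group of the compositum of all $\mathbb Z_p$-extensions of $L$. Let $C$ be the mapping fibre of
$$R\Gamma(G_S(L),M\otimes_kB)\to\prod_{\mathfrak p\mid p}R\Gamma(L_{\mathfrak p},M_{\mathfrak p}^-\otimes_kB).$$
By [FK], Proposition 1.6.5, $C$ is represented by a bounded complex of finite free $B$-modules, and its formation commutes with base change. A class $\psi=(a_i)\in\mathbb Z_p^d$ gives the map $B\to k((t))$, $x_i\mapsto(1+t)^{a_i}-1$. If $\psi$ is admissible, the first cohomology group of the specialized complex is $\operatorname{Sel}(L,M\otimes\Omega_\psi)$.

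For each differential of $C$, choose a minor of the largest size which is non-zero at $\psi_0$, and let $f\in B$ be their product. The inequality holds at every admissible $\psi$ at which $f$ is non-zero, and this is an open condition. If $f$ vanished on a non-empty open set of $\psi$, it would vanish on a product of $d$ infinite subsets of $tk[[t]]$. Strassmann's theorem, applied one variable at a time, would then give $f=0$. ∎

## § 2. Lagrangian subspaces in general position

In this section $M\ne0$ and $\nu_K(M)=0$. Let $K_1/K$ be a finite Galois extension such that $G_{K_1}$ acts trivially on $M$. Let $\mathfrak p_i$ run through the primes of $K_1$ above $p$, let $d_i$ be the degree of $\mathfrak p_i$ over $\mathbb Q_p$ (that is, $[K_{1,\mathfrak p_i}:\mathbb Q_p]$), and let $M_i=M^+_{\mathfrak p_i}$. We regard $M$ as an $\mathbb F_p$-space, and put $\bar M=M\otimes\bar{\mathbb F}_p$ and $\bar M_i=M_i\otimes\bar{\mathbb F}_p$.

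**Lemma 2.1.** *Every subspace $N$ of $\bar M$ satisfies $\sum_id_i\big(\dim(N\cap\bar M_i)-\frac12\dim N\big)\le0$.*

Proof. Call the left side $\epsilon(N)$. We have $\epsilon(N+N')+\epsilon(N\cap N')\ge\epsilon(N)+\epsilon(N')$, so there is a unique largest $N$ at which $\epsilon$ is maximal. It is stable under $\operatorname{Gal}(K_1/K)$, under $k^\times$, and under $\operatorname{Gal}(\bar{\mathbb F}_p/\mathbb F_p)$. So it is $N_0\otimes\bar{\mathbb F}_p$ for a $k[G_K]$-submodule $N_0$, and $\epsilon(N)$ is a positive multiple of $\delta_K(N_0)\le0$. ∎

We use the following theorem on non-commutative rank. It combines results of Cohn, Amitsur, and Fortin–Reutenauer [FR]; see [IQS], § 1.

**Theorem 2.2.** *Let $V,V'$ be finite-dimensional spaces over an algebraically closed field $F$, and let $\mathcal F\subset\operatorname{Hom}(V,V')$ be a linear subspace. Suppose $\dim\sum_{f\in\mathcal F}f(V_0)\ge\dim V_0$ for every subspace $V_0\subset V$. Then for some $n\ge1$ the space $\mathcal F\otimes_F\operatorname{End}(F^n)$ contains an injective map.*

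The theorem is usually stated for $\dim V=\dim V'$. To reduce to that case, add a summand to $V$ and allow arbitrary maps on it.

**Proposition 2.3.** *There is an integer $n_0\ge1$ with the following property. Let $e$ be a multiple of $n_0$, and let $W_i$ be symplectic $\mathbb F_p$-spaces of dimension $ed_i$. Then their orthogonal sum contains a Lagrangian subspace $\mathcal L$ such that*
$$\mathcal L\otimes M\to\bigoplus_iW_i\otimes(M/M_i)$$
*is injective.*

Proof. We first work over $F=\bar{\mathbb F}_p$. Put
$$d=\sum d_i,\qquad V=F^d\otimes_F\bar M,\qquad V'=\bigoplus_i F^{2d_i}\otimes_F(\bar M/\bar M_i).$$
Let $\mathcal F$ consist of the maps $(f_i\otimes\mathrm{pr}_i)_i$, where $f_i:F^d\to F^{2d_i}$ is arbitrary and $\mathrm{pr}_i$ is the projection. Given $V_0\subset V$, let $N$ be the smallest subspace with $V_0\subset F^d\otimes_FN$. Then $\sum_f f(V_0)=\bigoplus_i F^{2d_i}\otimes_F\mathrm{pr}_i(N)$. By Lemma 2.1 this has dimension at least $d\dim N\ge\dim V_0$.

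Let $n$ be given by Theorem 2.2. Put $U_i=F^{2nd_i}$ and $U=\bigoplus U_i$. Call a subspace $B\subset U$ of dimension $nd$ *good* if $B\otimes_F\bar M\to\bigoplus U_i\otimes_F(\bar M/\bar M_i)$ is injective. The theorem provides a good subspace, so the good subspaces form a non-empty open subset of the Grassmannian. The same is true for $U^\vee=\bigoplus U_i^\vee$.

Since $\dim U=2nd$, the map $B\mapsto B^\perp$ is an isomorphism between these two Grassmannians, which are irreducible. So there is a $B$, defined over some finite field $\mathbb F_q$, such that both $B$ and $B^\perp$ are good.

Over $\mathbb F_q$, the subspace $B\oplus B^\perp$ is Lagrangian in $\bigoplus(U_i\oplus U_i^\vee)$ and has the required property. Restrict scalars to $\mathbb F_p$, composing the form with the trace. This settles the case $e=n_0:=4n[\mathbb F_q:\mathbb F_p]$, since symplectic spaces of equal dimension are isomorphic. Direct sums give the multiples of $n_0$. ∎

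## § 3. Auxiliary primes

In this section and the next, $K$ contains $\mu_{p^2}$, and we identify $\mu_p$ with $\mathbb F_p$. Let $\kappa:G_K\to\mathbb Z_p$ be a surjection defining the cyclotomic $\mathbb Z_p$-extension, and let $\chi$ be its reduction modulo $p$.

For a finite prime $v$ put $P_v=H^1(K_v,\mathbb F_p)$. Cup product is a perfect pairing $\langle\ ,\ \rangle$ on $P_v$. It is alternating because $-1$ is a $p$-th power in $K$. The dimension of $P_v$ is $[K_v:\mathbb Q_p]+2$ if $v\mid p$, and $2$ otherwise. For $q\nmid p$ let $\varphi_q$ be a Frobenius lift. We choose a generator $\tau_q$ of the pro-$p$ inertia group so that
$$\langle x,y\rangle=x(\tau_q)y(\varphi_q)-x(\varphi_q)y(\tau_q)\qquad(x,y\in P_q).$$

Call a finite set $\Sigma$ of finite primes *large* if it contains the primes above $p$ and $\operatorname{Pic}(O_{K,\Sigma})/p=0$. Put
$$P_\Sigma=\bigoplus_{v\in\Sigma}P_v,\qquad H_\Sigma=H^1(G_\Sigma(K),\mathbb F_p).$$
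For large $\Sigma$, class field theory and Poitou–Tate duality show that $H_\Sigma$ embeds in $P_\Sigma$ as a Lagrangian subspace. By the Kummer sequence, the local invariants identify $H^2(G_\Sigma(K),\mathbb F_p)$ with the vectors of sum zero in $\mathbb F_p^\Sigma$.

**Definition 3.1.** A prime $q\nmid p$ is *deep* if $\kappa(\varphi_q)\equiv p^2\pmod{p^3}$, and *shallow* if $\kappa(\varphi_q)\not\equiv0\pmod{p^2}$.

**Lemma 3.2.** *Let $\Sigma$ be large and $y\in P_\Sigma$. There are infinitely many shallow primes $q\notin\Sigma$ such that*

a) *$x(\varphi_q)=\langle x,y\rangle$ for all $x\in H_\Sigma$;*

b) *some $u\in H_{\Sigma\cup\{q\}}$ has $u|_\Sigma=y$ and $u(\tau_q)=1$.*

*If $\langle\chi,y\rangle=0$, there are also infinitely many deep primes with these properties.*

Proof. Choose $g\in G_\Sigma(K)$ with $x(g)=\langle x,y\rangle$ for all $x\in H_\Sigma$. Multiplying $g$ by a $p$-th power preserves this, and changes $\kappa(g)$ by an arbitrary element of $p\mathbb Z_p$. So we may arrange that $\kappa(g)\not\equiv0\pmod{p^2}$. If $\chi(g)=0$, we may instead arrange that $\kappa(g)\equiv p^2\pmod{p^3}$. Chebotarev's theorem gives primes of the required kind satisfying a).

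Take $y_q\in P_q$ with $y_q(\tau_q)=1$. By a), the vector $(y,y_q)$ is orthogonal to $H_\Sigma$ in $P_{\Sigma\cup\{q\}}$. Let $P_q^{ur}$ be the unramified line. Then $H_\Sigma=H_{\Sigma\cup\{q\}}\cap(P_q^{ur})^\perp$, so $H_\Sigma^\perp=H_{\Sigma\cup\{q\}}+P_q^{ur}$. This gives b). ∎

## § 4. A metabelian extension

Let $\zeta$ be a primitive $p$-th root of unity and $\pi=\zeta-1$. Let $\mathcal G=\mathbb Z_p[\zeta]\rtimes\langle\sigma\rangle$, where $\sigma$ has order $p$ and acts by multiplication by $\zeta$. We write a homomorphism $\rho:G_K\to\mathcal G$ as $\rho(g)=c(g)\sigma^{\alpha(g)}$. Then $\alpha$ is a character with values in $\mathbb F_p$, and $c$ is a cocycle with values in the twisted module $\mathbb Z_p[\zeta](\alpha)$. Its reduction $\beta=c\bmod\pi$ is another character.

**Proposition 4.1.** *Let $\Sigma$ be large. For each $v\in\Sigma$ let $\alpha_v,\beta_v\in P_v$ satisfy $\alpha_v\neq0$ and $\langle\alpha_v,\beta_v\rangle=0$. Suppose that $\beta_v\notin\mathbb F_p\alpha_v$ for at least one $v$. Then there are a non-empty finite set $Q$ of shallow primes outside $\Sigma$ and a homomorphism $\rho:G_{\Sigma\cup Q}(K)\to\mathcal G$ whose characters $\alpha,\beta$ have the given components on $\Sigma$, with $\alpha$ ramified at every prime of $Q$.*

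Proof. Write $\alpha_\Sigma,\beta_\Sigma$ for the given vectors. By Lemma 3.2, choose a shallow prime $r$ and a class $u$ ramified at $r$ with $u|_\Sigma=\alpha_\Sigma-\beta_\Sigma$. Apply the lemma again to $\Sigma\cup\{r\}$, to get a shallow prime $r'$ and a class $\beta$ ramified at $r'$ with components $(\beta_\Sigma,0)$. Then
$$u(\varphi_{r'})=\langle\alpha_\Sigma-\beta_\Sigma,\beta_\Sigma\rangle=0.$$
Put $\alpha'=u+\beta$ and $\Sigma'=\Sigma\cup\{r,r'\}$. At every $v\in\Sigma'$ we have $\alpha'_v\ne0$ and $\langle\alpha'_v,\beta_v\rangle=0$.

Let $\Delta=\bigoplus_{v\in\Sigma'}\mathbb F_p\alpha'_v$ and $Z=H_{\Sigma'}\cap\Delta$. By hypothesis $\beta\notin Z$. So we can choose $y_1,\dots,y_z\in P_{\Sigma'}$, orthogonal to $\beta$, which give a basis of the dual of $Z$. Put $y_0=-(y_1+\dots+y_z)$. Lemma 3.2 for $\Sigma'$ gives distinct shallow primes $r_0,\dots,r_z$ and classes $u_i$ with $u_i|_{\Sigma'}=y_i$. Put
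$$\alpha=\alpha'+u_0+\dots+u_z,\qquad Q=\{r,r',r_0,\dots,r_z\},\qquad\Sigma''=\Sigma\cup Q.$$
Then $\alpha$ agrees with $\alpha'$ on $\Sigma'$ and is ramified at each $r_i$, while $\beta$ is trivial at each $r_i$. Thus $\alpha\cup\beta=0$.

We claim that a class $x\in H_{\Sigma''}$ with $x_v\in\mathbb F_p\alpha_v$ for all $v\in\Sigma''$ is a multiple of $\alpha$. Write $x=x_0+\sum c_iu_i$ with $x_0\in H_{\Sigma'}$. Then
$$\sum c_iy_i\in H_{\Sigma'}+\Delta\subset Z^\perp,$$
so the $c_i$ are all equal. After subtracting $c_0\alpha$ we may assume that $x\in Z$. At $r_i$ the class $x$ is now unramified and proportional to $\alpha$, hence zero. So $\langle x,y_i\rangle=0$ for all $i$, and $x=0$.

Put $G=G_{\Sigma''}(K)$. The claim implies that $\alpha\cup:H^1(G,\mathbb F_p)\to H^2(G,\mathbb F_p)$ is surjective. Indeed, suppose the linear form given by $(c_v)\in\mathbb F_p^{\Sigma''}$ kills the image. Then $(c_v\alpha_v)$ lies in $H_{\Sigma''}^\perp=H_{\Sigma''}$. So the $c_v$ are all equal, and the form vanishes on $H^2(G,\mathbb F_p)$.

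Up to sign, $\alpha\cup$ is the connecting map of
$$0\to\mathbb F_p\to(\mathbb Z_p[\zeta]/\pi^2)(\alpha)\to\mathbb F_p\to0.$$
(For $p=2$ there is an extra term $x\cup x$, which is zero here.) Let $\mathcal H=H^2(G,\mathbb Z_p[\zeta](\alpha))$. As $G$ has $p$-cohomological dimension at most $2$, surjectivity of the connecting map says that $\mathcal H/\pi^2=\mathcal H/\pi$. By Nakayama's lemma $\pi\mathcal H=0$, so $\mathcal H=H^2(G,\mathbb F_p)$. The obstruction to lifting $\beta$ to $H^1(G,\mathbb Z_p[\zeta](\alpha))$ is therefore $\pm\alpha\cup\beta=0$. A cocycle $c$ lifting $\beta$ defines $\rho$. ∎

Let $\ell:\mathbb Z_p[\zeta]\to\mathbb Z_p$ be the linear form with $\ell(\zeta^i)=1$ for $0<i<p$. Then $\ell(1)=1-p$.

**Lemma 4.2.** *The representation of $\mathcal G$ over $\mathbb F_p((s))$ induced from the character $(1+s)^\ell$ of $\mathbb Z_p[\zeta]$ has a stable $\mathbb F_p[[s]]$-lattice on which $c\sigma^a$ acts by*
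$$1+s(aX+bY)\pmod{s^2},\qquad b=c\bmod\pi.$$
*Here $X$ and $Y$ are matrices over $\mathbb F_p$, and $Y=1+C$ with $C^2=0$.*

Proof. Realize the representation on $\mathbb F_p((s))[\sigma]$. The element $1\in\mathbb Z_p[\zeta]$ multiplies $\sigma^i$ by $1+s$ for $i\ne0$, and by $(1+s)^{1-p}$ for $i=0$. So it acts as $(1+s)(1+\gamma\Pi)$, where $\Pi$ is the projection on $\sigma^0$ and $\gamma=(1+s^p)^{-1}-1$ has valuation $p$.

Take the lattice with basis $w_j=s^{-j}(\sigma-1)^j$ for $0\le j<p$, and put $w_p=0$. Then
$$(\sigma-1)w_j=sw_{j+1},\qquad\gamma\Pi w_j=(-1)^j\gamma s^{-j}w_0.$$
So $\sigma$ acts by $1+sX$, with $X$ the shift. The element $1\in\mathbb Z_p[\zeta]$ acts by $1+s(1+C)$ modulo $s^2$, where $Cw_{p-1}=\pm w_0$ and $C$ kills the other $w_j$. These two elements generate $\mathcal G$ topologically, and the coefficient of $s$ is a homomorphism on $\mathcal G$. ∎

Let $\rho$ be as in Proposition 4.1. Extend scalars in Lemma 4.2 to $R$ by $s=t^{p^2}$, pull back by $\rho$, and twist by $(1+t)^\kappa$. This gives a $G_K$-module $J$, free of rank $p$ over $R$. On $J/t^2$ an element $g$ acts by $1+t\chi(g)$, so the action on $\bar J=J/t$ is trivial. Let $L/K$ be the extension of degree $p$ cut out by $\alpha$. Since $1+s=(1+t)^{p^2}$, we have
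$$J[1/t]\simeq\operatorname{Ind}_{G_L}^{G_K}\Omega_\psi,\qquad\psi=(\kappa+p^2\,\ell\circ c)|_{G_L}.\tag{4.1}$$

**Lemma 4.3.** *Let $q\nmid p$ be a prime at which $\alpha$ ramifies, and choose $\varphi_q$ with $\alpha(\varphi_q)=0$. Let $M$ have trivial action. Let $\xi$ be a cocycle on $G_{K_q}$ with values in $M\otimes J$, and let $x$ be its reduction modulo $t$.*

a) *If $q$ is shallow, then $x(\tau_q)=0$.*

b) *If $q$ is deep, then $x(\tau_q)=\big(\alpha(\tau_q)X+\beta(\tau_q)Y\big)x(\varphi_q)$.*

Proof. Drop the subscript $q$. In the maximal pro-$p$ quotient of $G_{K_q}$ we have $\varphi\tau\varphi^{-1}=\tau^{Nq}$, and $Nq\equiv1\pmod{p^2}$. An element of $\mathcal G$ outside $\mathbb Z_p[\zeta]$ has order $p$ and generates its own centralizer. Hence $\rho(\varphi)$ is a power of $\rho(\tau)$, and $\alpha(\varphi)=0$ forces $\rho(\varphi)=1$.

The cocycle defines a homomorphism to $(M\otimes J)\rtimes\operatorname{Aut}(J)$ with pro-$p$ image. The image of $\tau$ has order dividing $p^2$, so it commutes with that of $\varphi$. This means that
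$$\big((1+t)^{\kappa(\varphi)}-1\big)\xi(\tau)=(\tau-1)\xi(\varphi).$$
The operator $\tau-1$ is $s(\alpha(\tau)X+\beta(\tau)Y)$ modulo $s^2$. In case a) the scalar on the left has smaller valuation than $s$. In case b) it is congruent to $s$ modulo $s^2$. ∎

## § 5. The computation of $s_\psi(M)$

The field $K$ is again arbitrary.

**Theorem 5.1.** *If $\nu_K(M)=0$, there are a totally imaginary finite extension $L/K$ and an admissible $\psi:G_L\to\mathbb Z_p$ with $s_\psi(M)=0$.*

Proof. We may assume $M\neq0$. We first enlarge the base field. Choose $K_1\supset\mu_{p^2}$ as in § 2, and an extension of $K_1$ of degree divisible by the integer $n_0$ of Proposition 2.3. Then pass to a high layer of the cyclotomic $\mathbb Z_p$-extension of that field. From now on we call this layer $K$, and use the notation of §§ 3 and 4. If the layer is high enough, $\kappa$ maps the inertia group of each prime above $p$ onto $\mathbb Z_p$, and $\chi_v\ne0$ for all $v\in S$.

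Enlarging $S$ can only enlarge the Selmer group. By Chebotarev's theorem the primes $v$ with $\chi(\varphi_v)\neq0$ generate the class group modulo $p$. So we may assume that $S$ is large, and still that $\chi_v\ne0$ for all $v\in S$.

*A Lagrangian subspace with no Selmer classes.* For $v\in S$ choose $\chi'_v\in P_v$ with $\langle\chi_v,\chi'_v\rangle=1$. Let $W_v$ be the orthogonal complement of $\chi_v$ and $\chi_v'$. It has dimension $[K_v:\mathbb Q_p]$ if $v\mid p$, and is zero otherwise. The sum of the $W_v$ over the primes above $\mathfrak p_i$ has dimension $[K:K_1]d_i$, so Proposition 2.3 gives a Lagrangian $\mathcal L\subset\bigoplus W_v$. Then
$$H^\sharp=\mathcal L\oplus\mathbb F_p\chi\oplus\Big\{\sum a_v\chi'_v:\ \sum a_v=0\Big\}$$
is Lagrangian in $P_S$. It has the following property.

$(*)$ *Let $y\in H^\sharp\otimes M$. Suppose that $\langle\chi_v,y_v\rangle=0$ for all $v\in S$, and that $y_v\in P_v\otimes M_v^++\chi_v\otimes M$ for all $v\mid p$. Then $y\in\chi\otimes M$.*

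Indeed, the first condition kills the component of $y$ in the third summand. The second condition, projected to $W_v$, kills its component in $\mathcal L\otimes M$.

*The deep primes.* The Lagrangians $H_S$ and $H^\sharp$ both contain $\chi$. There is a symplectic basis $e_i,f'_i$ $(1\le i\le r)$ of $P_S$, with $\langle e_i,f'_j\rangle=\delta_{ij}$, such that the $e_i$ span $H_S$ and $f'_1,\dots,f'_m,e_{m+1},\dots,e_r$ span $H^\sharp$. Put $f_i=f'_i-e_i$ for $i\le m$. The $f_i$ are orthogonal to each other and to $\chi$. The map
$$x\mapsto x+\sum_{i\le m}\langle x,f_i\rangle f_i\tag{5.1}$$
is an isomorphism from $H_S$ to $H^\sharp$ which fixes $\chi$.

Use Lemma 3.2 to choose deep primes $q_1,q_1',\dots,q_m,q_m'$ one after another, with classes $u_1,u_1',\dots,u_m,u_m'$. For both $q_i$ and $q_i'$, take $y$ to be $f_i$ on $S$ and zero at the primes already chosen. Since $\langle f_i,f_j\rangle=0$, part a) of the lemma shows that each class is also trivial at the primes chosen after it. Let $\Sigma$ consist of $S$ and these $2m$ primes. Then $H_\Sigma$ is the direct sum of $H_S$ and the span of the $u_i,u_i'$.

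*The field $L$.* We apply Proposition 4.1 with the following local components:

- At $q_i$, both $\alpha$ and $\beta$ agree with $u_i$.
- At $q_i'$, $\alpha$ agrees with $-u_i'$, and $\beta$ is zero.
- At $v\in S$, $\alpha_v=\chi_v$. We take $\beta_v=0$, except that at one prime above $p$ we take a non-zero element of $W_v$.

We obtain $Q$, $J$, $L$ and $\psi$ as in (4.1). As $\alpha$ ramifies outside $p$, it is not a multiple of $\chi$, so $\psi$ is surjective. Moreover $\psi\equiv\kappa\pmod{p^2}$ and $[L:K]=p$, so $\psi$ is admissible.

*The vanishing.* Let $G=G_{\Sigma\cup Q}(K)$. Let $\mathcal S\subset H^1(G,M\otimes J)$ consist of the classes which vanish in $H^1(K_v,M_v^-\otimes J[1/t])$ for all $v\mid p$. This is a saturated submodule of a finitely generated $R$-module. By (4.1) and Shapiro's lemma, it suffices to show that $\mathcal S$ is torsion.

Let $\xi\in\mathcal S$, and let $x\in H_{\Sigma\cup Q}\otimes M\otimes\bar J$ be its reduction. Since $x$ lifts modulo $t^2$, we have $\chi\cup x=0$.

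For $v\mid p$, the image of $\xi$ in $M_v^-\otimes J$ is given on $G_{K_v}$ by $g\mapsto(g-1)a$, with $a\in M_v^-\otimes J[1/t]$. Take $g\in G_{K_v}$ with $\chi(g)\ne0$. Then $g-1$ is $t$ times an automorphism of $J$, so $ta$ is integral. Hence the image of $x_v$ lies in $\chi_v\otimes M_v^-\otimes\bar J$. Thus for every linear form $\omega$ on $\bar J$, the vector $\omega(x)|_S\in P_S\otimes M$ satisfies the two conditions in $(*)$.

By Lemma 4.3 a), $x$ is unramified at $Q$. So
$$x=x_0+\sum_i\big(u_i\otimes x(\tau_{q_i})+u'_i\otimes x(\tau_{q'_i})\big),\qquad x_0\in H_S\otimes M\otimes\bar J.$$
Put $b_i=\langle x_0,f_i\rangle\in M\otimes\bar J$. At the primes $q_i$ and $q_i'$, the Frobenius lifts of Lemma 4.3 are killed by all the $u_j$ and $u_j'$. Therefore $x(\varphi_{q_i})=x(\varphi_{q'_i})=b_i$. Lemma 4.3 b) gives
$$x(\tau_{q_i})=(X+Y)b_i,\qquad x(\tau_{q'_i})=-Xb_i.$$
Both $u_i$ and $u_i'$ restrict to $f_i$ on $S$. So $X$ cancels, and
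$$x|_S=x_0+\sum_if_i\otimes Yb_i.\tag{5.2}$$

First let $\omega$ vanish on $C\bar J$, so that $\omega Y=\omega$. By (5.2), $\omega(x)|_S$ is the image of $\omega(x_0)$ under (5.1). By $(*)$ we get $\omega(x_0)\in\chi\otimes M$, and so $\omega(b_i)=0$. It follows that $b_i\in M\otimes C\bar J$. Since $C^2=0$, this gives $Yb_i=b_i$.

The same argument now applies to every $\omega$. It shows that all the $b_i$ vanish, and that $x=\chi\otimes\bar a$ for some $a\in M\otimes J$.

But $\chi\otimes\bar a$ is the reduction of the torsion class $g\mapsto t^{-1}(g-1)a$. So $\xi$ is the sum of a torsion class and a multiple of $t$. As $\mathcal S$ is saturated, $\mathcal S=\mathcal S_{tors}+t\mathcal S$. By Nakayama's lemma $\mathcal S$ is torsion. ∎

**Theorem 5.2.** *Let $M$ be any filtered module over a finite field of characteristic $p$. There is a totally imaginary finite extension $L/K$ such that, for a dense open set of admissible $\mathbb Z_p$-extensions $L_\infty/L$,*
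$$\operatorname{corank}\operatorname{Sel}(L_\infty,M)=[L:K]\,\nu_K(M).$$
*For every totally imaginary $L$ and every admissible $L_\infty$, the left side is at least the right side. In particular, the Selmer group can be made finite in this way if and only if $\nu_K(M)=0$.*

Proof. The lower bound is given by Propositions 1.3 and 1.4 c).

Choose $N\subset M$ with $\delta_K(N)=\nu_K(M)$. A submodule of $M/N$ has the form $N'/N$, and a submodule of $N^*$ has the form $(N/N')^*$. In either case its invariant is $\delta_K(N')-\delta_K(N)\le0$. So $\nu_K(M/N\oplus N^*)=0$, and Theorem 5.1 gives $L$ and $\psi$ with $s_\psi(M/N)=s_\psi(N^*)=0$. By Proposition 1.4,
$$s_\psi(M)=s_\psi(N)=\delta_L(N)=[L:K]\,\nu_K(M).$$
Now apply Proposition 1.5. ∎

## § 6. $p$-adic representations

Let $E$ be a finite extension of $\mathbb Q_p$, with ring of integers $\mathcal O$ and uniformizer $\varpi$. Let $V$ be a filtered module over $E$, unramified outside $S$, and let $T$ be a $G_K$-stable lattice. We put $T_w^+=T\cap V_w^+$, and filter $T/\varpi T$ and $D=V/T$ by the images of $T_w^+$ and $V_w^+$. The first formula of Definition 1.2 then defines $\operatorname{Sel}(L_\infty,D)$. Its dual $\mathfrak X(T)$ is a finitely generated module over $\Lambda=\mathcal O[[\operatorname{Gal}(L_\infty/L)]]$.

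The next lemma is a simple instance of Langton's semistable reduction [La].

**Lemma 6.1.** *If $V$ is irreducible, it has a stable lattice $T$ with $\nu_K(T/\varpi T)=\max(0,\delta_K(V))$.*

Proof. Write $d_{\mathfrak p}=[K_{\mathfrak p}:\mathbb Q_p]$ and $c=\sum d_{\mathfrak p}\dim V_{\mathfrak p}^+/\dim V$. Fix a stable lattice $T_0$. For a stable lattice $T\subset T_0$ put
$$h(T)=\sum_{\mathfrak p} d_{\mathfrak p}\operatorname{length}(T_{0,\mathfrak p}^+/T_{\mathfrak p}^+)-c\operatorname{length}(T_0/T).$$
Then $h(\varpi T)=h(T)$. An irreducible representation has only finitely many stable lattices up to homothety, so we may choose $T$ with $h(T)$ minimal.

Let $N$ be a submodule of $T/\varpi T$, and let $T'$ be its preimage in $T$. Then
$$0\le h(T')-h(T)=c\dim N-\sum d_{\mathfrak p}\dim N_{\mathfrak p}^+.$$
So $\delta_K(N)\le\delta_K(V)\dim N/\dim V$, with equality for $N=0$ and for $N=T/\varpi T$. ∎

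**Theorem 6.2.** *Let $V$ be a direct sum of irreducible filtered modules $V_j$ over $E$. There are a stable lattice $T$ and a finite extension $L/K$ such that, for a dense open set of admissible $\mathbb Z_p$-extensions of $L$, the module $\mathfrak X(T)$ has $\mu$-invariant zero and $\Lambda$-rank*
$$r=[L:K]\sum_j\max(0,\delta_K(V_j)).$$
*In particular, if every $\delta_K(V_j)\le0$, then $\mathfrak X(T)$ is a finitely generated $\mathcal O$-module.*

Proof. Let $T$ be the sum of the lattices $T_j$ given by Lemma 6.1, and let $M=T/\varpi T$. Then $[L:K]\nu_K(M)=r$. Choose $L$ and $L_\infty$ by Theorem 5.2.

Consider the map $\operatorname{Sel}(L_\infty,M)\to\operatorname{Sel}(L_\infty,D)[\varpi]$. Its kernel lies in $H^0(L_\infty,D)/\varpi$. Its cokernel is a subquotient of $\prod_{w\mid p}H^0(L_{\infty,w},D_w^-)/\varpi$. Both are finite, because $L_\infty$ has only finitely many primes above $p$. So $\mathfrak X(T)/\varpi$ has rank $r$ over $\Lambda/\varpi$.

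On the other hand we have the Euler characteristic formulas over $\Lambda$ ([G4], Propositions 4.1 and 4.2). The global $H^1$ of $V_j/T_j$ has corank at least $\frac12[L:\mathbb Q]\dim V_j$. The target of the localization map has corank $\sum_{\mathfrak p}[L_{\mathfrak p}:\mathbb Q_p]\dim V_{j,\mathfrak p}^-$. Hence $\mathfrak X(T_j)$ has rank at least $\delta_L(V_j)$, and $\mathfrak X(T)$ has rank at least $r$.

By the structure theorem for $\Lambda$-modules, the rank of $\mathfrak X(T)/\varpi$ is the rank of $\mathfrak X(T)$ plus the number of elementary factors of the form $\Lambda/\varpi^m$. So the rank is $r$, and there are no such factors. ∎

The last assertion applies to every irreducible $V$ of even dimension with stable subspaces of half the dimension at the primes above $p$. Examples are the representation of a $p$-ordinary Hilbert cusp form and the odd symmetric powers of a $p$-ordinary elliptic curve without complex multiplication.

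## § 7. Abelian varieties

Let $A$ be an abelian variety of dimension $g$ over $K$, and let $V=V_pA$. Let $V_w^+$ be the smallest subspace such that an open subgroup of the inertia group at $w$ acts trivially on $V/V_w^+$. This definition is compatible with direct sum decompositions of $V$.

We use two results of Coates and Greenberg [CG]. First, $V^+_{\mathfrak p}$ is the rational Tate module of the formal group over a field where $A$ is semistable, so it has dimension $h_{\mathfrak p}$ (§ 4 of [CG]). Second, over a ramified $\mathbb Z_p$-extension of a $p$-adic field, the image of the Kummer map in $H^1(A[p^\infty])$ is the kernel of the map to $H^1(A[p^\infty]_w^-)$ (Theorem 2.13 and Proposition 4.3 of [CG]).

The proof of the following lemma is Faltings's determinant argument [F].

**Lemma 7.1.** *Every subrepresentation $V'$ of $V$ has $\delta_K(V')\ge0$.*

Proof. At $\mathfrak p\mid p$ the representation $V'$ is Hodge–Tate with weights $0$ and $1$, where the cyclotomic character $\varepsilon$ has weight $1$. Let $m_{\mathfrak p}$ be the multiplicity of the weight $1$. The quotient $V'/V_{\mathfrak p}'^+$ has only the weight $0$, so $m_{\mathfrak p}\le\dim V_{\mathfrak p}'^+$.

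The character $\det V'$ agrees with $\varepsilon^{m_{\mathfrak p}}$ on an open subgroup of the inertia group at $\mathfrak p$. So its composite with the transfer from $G_{\mathbb Q}$ is $\varepsilon^m$ times a character of finite order, where $m=\sum[K_{\mathfrak p}:\mathbb Q_p]m_{\mathfrak p}$. At a prime $q\nmid p$ of good reduction, the eigenvalues of Frobenius on $V'$ have absolute value $(Nq)^{1/2}$. Hence $m=\frac12[K:\mathbb Q]\dim V'$. ∎

**Theorem 7.2.** *Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and let $p$ be any prime. There are an abelian variety $A'$, isogenous to $A$ over $K$, and a finite extension $L/K$ with the following property. For all $L_\infty$ in a dense open set of $\mathbb Z_p$-extensions of $L$,*
$$\operatorname{rank}_\Lambda\mathfrak X(A)=\operatorname{rank}_\Lambda\mathfrak X(A')=\sum_{\mathfrak p\mid p}[L_{\mathfrak p}:\mathbb Q_p](h_{\mathfrak p}-g),\qquad\mu(\mathfrak X(A'))=0.$$

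Proof. Let $S$ contain the primes above $p$ and the primes of bad reduction. By [F], $V$ is a direct sum of irreducible representations $V_j$, and this is a sum of filtered modules. By Lemma 7.1,
$$\sum_j\max(0,\delta_K(V_j))=\delta_K(V)=\sum_{\mathfrak p\mid p}[K_{\mathfrak p}:\mathbb Q_p](h_{\mathfrak p}-g).$$
Take $T$, $L$ and $L_\infty$ from Theorem 6.2, and let $A'$ be the isogenous variety with Tate module $T$.

All primes above $p$ ramify in $L_\infty$. By the results quoted from [CG], the classical Selmer group of $A'$ is therefore the subgroup of $\operatorname{Sel}(L_\infty,V/T)$ defined by the local conditions at the primes $w\nmid p$ above $S$. There are finitely many such $w$, and each $H^1(L_{\infty,w},V/T)$ is cofinitely generated over $\mathbb Z_p$. So $\mathfrak X(A')$ has the same rank and $\mu$-invariant as $\mathfrak X(T)$. The rank is an isogeny invariant. ∎

**Corollary 7.3.** *Suppose that $A$ is potentially ordinary at the primes above $p$. Then for $A'$ and $L_\infty$ as in Theorem 7.2, $\mathfrak X(A')$ is a finitely generated $\mathbb Z_p$-module, and $A(L_\infty)$ is finitely generated modulo torsion.*

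Proof. The first assertion holds because the rank and the $\mu$-invariant are both zero.

Let $L_n$ be the layers of $L_\infty/L$, and put $\Gamma_n=\operatorname{Gal}(L_\infty/L_n)$. The group $A(L_\infty)[p^\infty]$ is cofinitely generated and has finitely many $\Gamma_n$-invariants, so its $H^1$ is finite. The prime-to-$p$ torsion has trivial $H^1$. Thus $H^1(\Gamma_n,A(L_\infty)_{tors})$ is finite.

It follows that $A(L_n)\otimes\mathbb Q_p/\mathbb Z_p$ maps to the Selmer group over $L_\infty$ with finite kernel. That Selmer group has finite $\mathbb Z_p$-corank, so the ranks of the $A(L_n)$ are bounded. Choose $n$ for which the rank is largest. Every $P\in A(L_\infty)$ then has a non-zero multiple in $A(L_n)$. Sending $P$ to the cocycle $\gamma\mapsto\gamma P-P$ embeds
$$A(L_\infty)/\big(A(L_n)+A(L_\infty)_{tors}\big)$$
in the finite group $H^1(\Gamma_n,A(L_\infty)_{tors})$. The Mordell–Weil theorem for $L_n$ completes the proof. ∎
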